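# Boundary traces of planar diffusions without shift invariance

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kwaśnicki proved that the boundary traces of shift-invariant diffusions in the half-plane are exactly the Lévy processes with completely monotone jumps. We remove shift invariance from both directions of this characterisation. A Feller process on the line or the circle is the boundary trace of a continuous strong Markov process in the half-plane or the disc if and only if its jumps are circularly totally positive. No symmetry, ellipticity or smoothness is assumed.

## 1. Introduction

### 1.1 Previous results

Molchanov and Ostrovskii [16] realised symmetric stable processes as boundary traces of diffusions. Kwaśnicki and Mucha [14] and Assing and Herman [1] extended this to diffusions with independent horizontal and vertical components. The strongest known characterisation in the plane is the following.

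**Theorem (Kwaśnicki [10]).** *Let $(X,Y)$ be a continuous strong Markov process in $\mathbb R\times[0,R)$, invariant under horizontal shifts, with $Y$ irreducible and killed only on approaching $R$. Its boundary trace is a possibly killed Lévy process with completely monotone jumps: the Lévy measure has a density $\nu$, and $\nu(x)$, $\nu(-x)$ are completely monotone on $(0,\infty)$. Conversely, each such Lévy process is the trace of a unique such diffusion in which $Y$ is reflected Brownian motion and $X$ is a local martingale.*

The analytic version [11] and the recent work on Poisson kernels [12, 13] also assume shift invariance.

Without shift invariance, necessary determinantal conditions are known. Ingerman and Morrow [7] proved them for Dirichlet-to-Neumann kernels of $C^2$ conductivities, and Fomin [6] for hitting distributions of planar Markov processes. For *finite symmetric* networks these conditions are also sufficient, by Colin de Verdière, Gitler and Vertigan [3] and Curtis, Ingerman and Morrow [4]. I know of no earlier sufficiency theorem of this kind in the continuum.

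### 1.2 The new result

Let $D$ be the open unit disc and $\mathbb T=\partial D$. A *diffusion* is a conservative strong Markov process (a Borel right process) $X$ in $\overline D$ with continuous paths. A *boundary local time* is a finite, nondecreasing, continuous additive functional $L$ that increases only when $X\in\mathbb T$, starts increasing immediately if $X_0\in\mathbb T$, and has $L_\infty=\infty$. The *boundary trace* is $X(\tau_u)$, where $\tau_u=\inf\{t:L_t>u\}$.

Let $Z$ be a conservative Feller process on $\mathbb T$, with generator $A$, domain $\mathcal D\subset C(\mathbb T)$ and resolvent $U_\lambda$. With $\mu$ the uniform distribution, its *jump measure* is
$$\mathcal J(B)=\mathbb E^\mu\sum_{t:\,Z_{t-}\ne Z_t}e^{-t}\,\mathbf 1_B(Z_{t-},Z_t).$$

This setting includes the half-plane, because the one-point compactification of $\mathbb R\times[0,R)$ is a closed disc. A possibly killed Feller process on $\mathbb R$ is a conservative Feller process on $\mathbb R\cup\{\infty\}$ with a trap at $\infty$. By a diffusion in the half-plane we mean a diffusion in the disc with a trap at $\infty$, where local time grows linearly. The diffusions in the converse part of Kwaśnicki's theorem are of this type.

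*Test functions* are elements of $C^\infty(\mathbb T)$ or, on the line, constants plus elements of $C_c^\infty(\mathbb R)$. We say that $Z$ has *Lévy kernel* $N$ if $\mathcal D$ contains the test functions and $A\psi(x)=\int\psi(y)N(x,dy)$ for every test function $\psi$ vanishing near $x$. On the line, $N(x,\{\infty\})$ is the killing rate.

**Definition.** Consider pairwise disjoint closed arcs, possibly single points, that appear in the cyclic order $I_1,\dots,I_r,J_r,\dots,J_1$, where $r\ge1$. A measure $\mathcal J$ or a kernel $N$ is *circularly totally positive* (CTP) if, for all such arcs and all $x_a\in I_a$,
$$\det\big(\mathcal J(I_a\times J_b)\big)_{a,b=1}^r\ge0,\qquad\text{respectively}\qquad \det\big(N(x_a,J_b)\big)_{a,b=1}^r\ge0 .$$

**Theorem 1.1.** *For every conservative Feller process $Z$ on $\mathbb T$ the following are equivalent.*

* *(a) $Z$ is equal in law, from every starting point, to the boundary trace of a diffusion in $\overline D$.*
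* *(b) The jump measure $\mathcal J$ is CTP.*
* *(c) The kernel $U_\lambda$ is CTP for every $\lambda>0$.*

*If $Z$ has a Lévy kernel $N$, they are also equivalent to:*

* *(d) $N$ is CTP.*

*The diffusion in (a) can be chosen so that every trap of $Z$ is a trap of $X$. Hence the same equivalences hold for possibly killed Feller processes on $\mathbb R$ and diffusions in the half-plane.*

The main new assertion is (b)⇒(a). The implication (a)⇒(c) is a general form of the phenomenon found in [6, 7].

**Corollary 1.2.**

1. *A Lévy process is the trace of some diffusion in the half-plane, shift-invariant or not, if and only if it has completely monotone jumps.*
2. *Let $\nu$ be the Lévy density of a process with completely monotone jumps, and let $p,q\ge0$ be Borel functions. Every Feller process on $\mathbb R$ with Lévy kernel $p(x)\nu(y-x)q(y)\,dy$ is a boundary trace, whatever its drift and diffusion coefficients.*
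3. *A Feller process on $\mathbb R$ with Lévy kernel $p(x)|y-x|^{-1-\alpha(x)}dy$, where $p>0$ and $0<\alpha<2$, is a boundary trace if and only if $\alpha$ is constant.*

As in [10], the diffusion may be degenerate. No uniqueness is claimed: already for finite networks, star–triangle moves change the interior without changing the trace. When $Z$ is a Lévy process, our construction need not produce Kwaśnicki's shift-invariant diffusion.

Let (c′) denote (c) restricted to $\lambda\ge1$. Section 2 proves (a)⇒(c)⇒(b) and (c)⇒(d)⇒(b). Section 3 associates a saddle surface with every finite CTP Markov chain. Section 4 uses these surfaces to prove (b)⇒(c′). Sections 5 and 6 prove (c′)⇒(a) by taking a limit of the surfaces and building a diffusion on it.

## 2. Necessity

Write $\kappa=\mu U_1$ and $A_\beta=\beta^2U_\beta-\beta$. Recall that $A_\beta f\to Af$ uniformly as $\beta\to\infty$, for $f\in\mathcal D$.

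**Lemma 2.1.** *If $\phi,\psi\in C(\mathbb T)$ are nonnegative and have disjoint supports, then*
$$\mathcal J(\phi\otimes\psi)=\lim_{\beta\to\infty}\beta^2\int\phi\,U_\beta\psi\,d\kappa<\infty .$$

*Proof.* Put $T_0=0$. Let $S_j$ be the first time $\ge T_{j-1}$ at which $Z\in\operatorname{supp}\phi$, and $T_j$ the first time $\ge S_j$ at which $Z\in\operatorname{supp}\psi$. Choose a nonnegative $f\in\mathcal D$ with $f\le\frac13$ on $\operatorname{supp}\phi$ and $f\ge\frac23$ on $\operatorname{supp}\psi$. Dynkin's formula gives $\mathbb P^x(T_1\le t)\le\frac12+\frac32t\|Af\|$ for $x\in\operatorname{supp}\phi$. So $\mathbb E^xe^{-T_1}$ is bounded away from $1$ there, and the strong Markov property gives $\mathbb E^\mu\sum_je^{-S_j}<\infty$.

Let $Y_t=t^{-1}\int_0^\infty e^{-s}\phi(Z_s)\psi(Z_{s+t})\,ds$. The integrand vanishes outside the intervals $[S_j\vee(T_j-t),T_j)$ with $T_j<\infty$. The contribution of the $j$th interval is at most $\|\phi\|\|\psi\|e^{-S_j}$, and it tends to $e^{-T_j}\phi(Z_{T_j-})\psi(Z_{T_j})$ as $t\to0$. Every jump with $\phi(Z_{s-})\psi(Z_s)>0$ occurs at some $T_j$. Thus $\mathbb E^\mu Y_t$ is bounded and tends to $\mathcal J(\phi\otimes\psi)$. Finally,
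$$\beta^2\int\phi\,U_\beta\psi\,d\kappa=\int_0^\infty\beta^2te^{-\beta t}\,\mathbb E^\mu Y_t\,dt.\qquad\square$$

The determinants defining CTP are the values, on products of arcs, of finite signed measures on $\prod I_a\times\prod J_b$ or on $\prod J_b$. CTP says that these measures are nonnegative. So the indicators of the arcs may be replaced by any nonnegative integrable functions vanishing outside them. Conversely, by enlarging the arcs slightly and approximating, it suffices to check CTP on continuous functions, or on test functions.

**Proof of (c)⇒(b) and (c)⇒(d)⇒(b).** Integrate $\det(\beta^2U_\beta\psi_b(x_a))\ge0$ against $\prod_a\phi_a(x_a)\kappa(dx_a)$ and apply Lemma 2.1. This gives (b).

If $Z$ has a Lévy kernel and $\psi$ is a test function, then $\beta^2U_\beta\psi=A_\beta\psi\to N\psi$ uniformly off $\operatorname{supp}\psi$. This proves (c)⇒(d). By Lemma 2.1 it also shows that $\mathcal J(dx,dy)=\kappa(dx)N(x,dy)$ off the diagonal, whence (d)⇒(b). $\square$

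Call a bounded nonnegative kernel $U$ *non-crossing* if it has the following property. Whenever $g\in C(\mathbb T)$ and $f=Ug$ is nonzero at $x_1,\dots,x_r$ and takes both signs there, there are points $y_1,\dots,y_r\in\mathbb T$ such that

* $f(x_a)g(y_a)>0$ for every $a$;
* the chords $[x_a,y_a]$ and $[x_b,y_b]$ are disjoint whenever $f(x_a)f(x_b)<0$.

This is a variant of the alternating property of [7].

**Lemma 2.2.** *A non-crossing kernel is CTP.*

*Proof.* Let $x_1,\dots,x_r,J_r,\dots,J_1$ be in cyclic order, let $\psi_b\ge0$ be continuous and supported in $J_b$, and put $K=(U\psi_b(x_a))$. We show $\det K\ge0$ by induction on $r$. We may assume that $r\ge2$ and that $K$ is invertible.

Given $w$ with $(-1)^aw_a>0$, put $c=K^{-1}w$ and $g=\sum c_b\psi_b$. Then $y_a\in J_{b(a)}$ for some $b(a)$ with $(-1)^ac_{b(a)}>0$. Thus $b(a)\neq b(a+1)$, and disjointness of the chords forces $b(a)<b(a+1)$. Hence $b(a)=a$.

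Since $w$ was arbitrary, $(-1)^{a+b}(K^{-1})_{ab}\ge0$ for all $a,b$. These numbers are the minors of $K$ of order $r-1$, divided by $\det K$. The minors are nonnegative by induction and not all zero, so $\det K>0$. $\square$

**Proof of (a)⇒(c).** For $g\in C(\mathbb T)$ and $z\in\overline D$ put
$$u(z)=\mathbb E^z\int_0^\infty e^{-\lambda L_t}g(X_t)\,dL_t .$$
Then $u=U_\lambda g$ on $\mathbb T$. The function $u$ is a difference of bounded excessive functions of the right process obtained by killing $X$ at rate $\lambda\,dL$. Hence $u(X_t)$ is almost surely right-continuous [18], and
$$e^{-\lambda L_t}u(X_t)+\int_0^te^{-\lambda L_s}g(X_s)\,dL_s$$
is a bounded right-continuous martingale.

Suppose $u(x)>0$, and stop at $T=\inf\{t:u(X_t)\le0\}$. We obtain
$$\mathbb E^x\int_0^Te^{-\lambda L_s}g(X_s)\,dL_s\ge u(x)>0 .$$
So some sample path joins $x$, within $\{u>0\}$, to a point $y\in\mathbb T$ with $g(y)>0$. The same holds with signs reversed. Curves of opposite signs are disjoint, so by the Jordan curve theorem the corresponding chords are disjoint. Thus $U_\lambda$ is non-crossing. $\square$

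## 3. Finite chains

Let $n\ge2$. A *CTP generator* is an $n\times n$ matrix $Q$ with zero row sums such that $\det(Q_{i_aj_b})\ge0$ whenever $i_1,\dots,i_r,j_r,\dots,j_1$ are distinct and in cyclic order modulo $n$.

Let $Q_i$ be the rows of $Q$, let $\delta_i$ be the unit row vectors, and put $d_i=\delta_{i+1}-\delta_i$, all with indices modulo $n$. The vectors
$$v_{2i-1}=(-1)^iQ_i,\qquad v_{2i}=(-1)^id_i\qquad(i\in\mathbb Z)$$
lie in the space $V=\{w\in\mathbb R^n:\sum w_i=0\}$ of dimension $k=n-1$. They satisfy $v_{j+2n}=(-1)^{k-1}v_j$. So for a $k$-element set $S\subset\mathbb Z/2n$ the number
$$[S]=\det(v_{j_1},\dots,v_{j_k}),\qquad j_1<\dots<j_k<j_1+2n,$$
does not depend on the representatives of $S$. Since $\sum_{i=1}^n(-1)^iv_{2i}=0$, Cramer's rule shows that $[S]$ has the same nonzero value for all $S$ consisting of even residues. Normalise the determinant on $V$ so that this value is $1$.

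For symmetric $Q$, the next lemma corresponds to Lam's embedding of electrical networks in the nonnegative Grassmannian [15]. See [2] for related positivity tests by circular minors.

**Lemma 3.1.** *If $Q$ is a CTP generator, then $[S]\ge0$ for all $S$.*

*Proof.* Let $I$ be the set of odd residues in $S$, and $C$ the set of even residues not in $S$. If $|I|=r$, then $|C|=r+1$. We may assume $r\ge1$. Call $S$ *separated* if $I$ and $C$ lie in disjoint arcs.

*Separated sets.* Write $I=\{2i_a-1\}$ and $C=\{2c_a\}$, with
$$i_1<\dots<i_r\le c_0<\dots<c_r<i_1+n .$$
Put $B_s=\{c_{s-1}+1,\dots,c_s\}$. We claim that
$$[S]=\det\Big(\sum_{j\in B_{r+1-b}}Q_{i_aj}\Big)_{a,b=1}^r. \tag{3.1}$$
Both sides are alternating multilinear functions of $Q_{i_1},\dots,Q_{i_r}$ on the $r$-dimensional space $V/\operatorname{span}\{d_c:2c\in S\}$. So it suffices to compare them when each $Q_{i_a}$ is replaced by $d_{c_{a-1}}$.

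The right side then equals $(-1)^{r(r-1)/2}$. On the left, $v_{2i_a-1}$ becomes $(-1)^{c_{a-1}-i_a}v_{2c_{a-1}}$. Sorting moves this vector past $c_{a-1}-i_a-(a-1)$ even elements of $S$. So the left side equals $\prod_a(-1)^{a-1}$, which proves (3.1). The right side of (3.1) is a sum of circular minors of $Q$, hence nonnegative.

*General sets.* Suppose $[S]<0$ with $r$ minimal, and fix $c^*\in C$. The vectors indexed by $(S\setminus I)\cup(C\setminus\{c^*\})$ form a basis. Expanding them in the basis indexed by $S$, and taking a nonzero term of the determinant, gives a bijection $\pi:I\to C\setminus\{c^*\}$ with
$$[(S\setminus\{a\})\cup\{\pi a\}]\ne0\qquad(a\in I).$$
By minimality these numbers are positive. Place $\mathbb Z/2n$ on a circle, and choose such a $\pi$ with the greatest total length of the chords $[a,\pi a]$.

We show that any two of these chords cross. Take $a\ne a'$ in $I$, and put $c=\pi a$, $c'=\pi a'$ and $\langle pq\rangle=[(S\setminus\{a,a'\})\cup\{p,q\}]$. By minimality and the choice of $\pi$,
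$$\langle aa'\rangle\langle cc'\rangle\le0,\qquad \langle ac'\rangle\langle a'c\rangle>0,\qquad \langle ac\rangle\langle a'c'\rangle\ge0 .$$
The three-term Plücker relation says that the product belonging to the two diagonals of the quadrilateral with vertices $a,a',c,c'$ is the sum of the other two products. So $aa'$ is not a diagonal. If $ac'$ were a diagonal, then $\langle ac\rangle\langle a'c'\rangle>0$. We could then exchange $\pi a$ and $\pi a'$, replacing two opposite sides by the diagonals and increasing the total length. Hence $ac$ is a diagonal, as claimed.

Renumber $I\cup C$ cyclically by $\mathbb Z/(2r+1)$. Pairwise crossing chords join antipodal points of the remaining $2r$ points. So for every $c^*\in C$ and $1\le j\le r$, exactly one of $c^*+j$ and $c^*+j+r$ belongs to $C$.

As $|C|=r+1$, the sets $C$ and $C-r$ meet, and we may assume $0,r\in C$. Taking $c^*=0$ and $c^*=r$ gives
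$$j\in C\iff j+r\notin C\iff j-1\in C\qquad(1\le j\le r).$$
Thus $C=\{0,\dots,r\}$ and $S$ is separated, a contradiction. $\square$

Consider a closed polygon $P_0,P_1,\dots,P_m=P_0$ in an affine space, with some indices designated as *corners*. Let $\Delta$ be a closed topological disc with distinct boundary points $p_0,\dots,p_{m-1}$ in cyclic order, and let $p_m=p_0$. A *filling* is a continuous map $F$ on $\Delta$ such that

* $F$ maps each arc $p_{j-1}p_j$, suitably parametrised, linearly onto $[P_{j-1},P_j]$;
* for every affine function $\ell$, each component of $\{\ell\circ F>0\}$ contains a corner $p_j$.

Our construction of fillings was suggested by the T-graphs of Kenyon and Sheffield [8].

Call a $k\times m$ matrix, $m>k\ge1$, *regular* if for each $r\le k$ all minors formed from the first $r$ rows and $r$ consecutive columns are positive. Sign changes are counted ignoring zeros.

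**Lemma 3.2.** *Let $e_1,\dots,e_m$ be the columns of a regular $k\times m$ matrix, and let $\sum\alpha_je_j=0$ with $\alpha\ne0$.*

1. *The sequence $\alpha$ has at least $k$ sign changes.*
2. *Suppose that it has exactly $k$, and no zero entries. Then the polygon $P_j=\sum_{l\le j}\alpha_le_l$, with corners at $0$ and at those $j$ for which $\alpha_j\alpha_{j+1}<0$, has a filling.*

*Proof.* We use induction on $k$. Rescale the columns and $\alpha$ by positive factors so that each $e_j$ has first coordinate $1$. Let $s_j=\alpha_1+\dots+\alpha_j$, which is the first coordinate of $P_j$. Since $s_0=s_m=0$, the sequence $\alpha$ has more sign changes than $s=(s_1,\dots,s_{m-1})\neq0$.

If $k\ge2$, the vectors $\tilde e_j=e_{j+1}-e_j\in\{0\}\times\mathbb R^{k-1}$ form a regular $(k-1)\times(m-1)$ matrix, as one sees by subtracting adjacent columns. Summation by parts gives $\sum s_j\tilde e_j=0$. Part 1 follows.

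For part 2 with $k=1$, take the harmonic extension of the boundary map. Each component of $\{\ell\circ F>0\}$ meets the boundary, along which $F$ is monotone between the two corners.

Let $k\ge2$. For $0<j<m$ we have $P_j\ne0$, since otherwise part 1, applied to the two halves of $\alpha$, would give $2k$ sign changes. Add a small generic combination of the other rows to the first row and rescale again. This preserves regularity and makes $s_j\ne0$ for $0<j<m$. By the above, $s$ has exactly $k-1$ sign changes. Define
$$R_j=P_j-s_je_j=P_{j-1}-s_{j-1}e_j\qquad(1\le j\le m).$$
Then $R_1=R_m=P_0$ and $R_{j+1}-R_j=-s_j\tilde e_j$. By induction this polygon has a filling on a disc $\tilde\Delta$, with boundary vertices $r_1,\dots,r_m=r_1$. The definition of $R_j$ gives two facts.

* (A) If $r_j\ne r_1$ is a corner of $\tilde\Delta$, then $s_{j-1}s_j<0$. So $R_j$ lies strictly between $P_{j-1}$ and $P_j$.
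* (B) If $0<j<m$ is not a corner of the original polygon, then $s_{j-1},s_j,s_{j+1}$ is strictly monotone. So $s_{j'}/s_j>1$ for one of $j'=j\pm1$, and $P_j$ lies strictly between $P_{j'}$ and $R_{\max(j,j')}$.

Attach to $\tilde\Delta$ triangles $r_jp_jr_{j+1}$ for $1\le j<m$, and then triangles $p_{j-1}r_jp_j$ for $1<j<m$. The result is a disc $\Delta$ with boundary vertices $p_0=r_1,p_1,\dots,p_{m-1}$. Extend $F$ affinely to the new triangles, with $F(p_j)=P_j$.

Take a component of $\{\ell\circ F>0\}$, and let $K$ be the set of its points where $\ell\circ F$ is largest. If $K$ meets a new triangle, it contains a vertex of that triangle. If $K$ meets $\tilde\Delta$, it contains a corner of $\tilde\Delta$: apply the filling property to $\ell-c$, with $c$ just below the maximum. By (A), therefore, $K$ contains some $p_j$. Choose one with $|s_j|$ largest. If it were not a corner, (B) would give $p_{j'}\in K$ with $|s_{j'}|>|s_j|$. So $F$ is a filling. $\square$

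**Proposition 3.3.** *Let $Q$ be a CTP generator, let $G_i$ be the rows of $G=(\mathrm{Id}-Q)^{-1}$, and let $\eta>0$. There are a closed disc $\Delta$, distinct boundary points $p_1,p_1',\dots,p_n,p_n'$ in cyclic order, and a continuous map $F:\Delta\to\{w\in\mathbb R^n:\sum w_i=1\}$ such that:*

1. *$F(p_i)=\delta_i$, $\|F(p_i')-G_i\|_1<\eta$, and $F(\Delta)$ contains the segment $[F(p_i),F(p_i')]$;*
2. *for every $g\in\mathbb R^n$, each component of $\{F\cdot g>0\}$ contains some $p_i$.*

*Proof.* Consider the closed polygon with successive vertices $\delta_i-Q_i,\ \delta_i,\ \delta_{i+1}$ for $i=1,\dots,n$, and with corners $\delta_i-Q_i$. Its $i$th triple of sides is
$$(Q_i,\,d_i,\,-Q_{i+1})=(-1)^i(v_{2i-1},\,v_{2i},\,v_{2i+1}).$$
Let $E$ be the $k\times3n$ matrix with these $v$'s as columns, and $\alpha$ the vector of the signs $(-1)^i$. Then $E\alpha=0$, and $\alpha$ has exactly $k$ sign changes. The matrix $E$ has rank $k$, and its maximal minors are nonnegative by Lemma 3.1.

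We can choose coordinates so that, for each $r$, the first $r$ rows of $E$ have nonnegative maximal minors. Indeed, suppose this holds for some $r\ge2$ and all larger values. Recombine the first $r$ rows, by a matrix of positive determinant, so that their first nonzero column becomes $(0,\dots,0,(-1)^{r-1})^T$. Expansion along that column gives the property for $r-1$.

For $0<\varepsilon<1$ the Gaussian matrix $T_\varepsilon=(\varepsilon^{(j-l)^2})_{j,l=1}^{3n}$ has all minors positive, and it tends to the identity as $\varepsilon\to0$. By the Cauchy–Binet formula $ET_\varepsilon$ is regular. For small $\varepsilon$, the vector $T_\varepsilon^{-1}\alpha$ has the same signs as $\alpha$. So Lemma 3.2, after a translation, gives fillings of polygons that converge to ours.

The corners $\delta_i-Q_i$ are affinely independent. Compose each filling with the affine map that sends its corners to $\delta_1,\dots,\delta_n$. As $\varepsilon\to0$ this map tends to $w\mapsto wG$, which sends $\delta_i$ to $G_i$. Take $\varepsilon$ small, and let $p_i$ be the $i$th corner and $p_i'$ the next vertex. $\square$

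## 4. From jumps to resolvents: (b)⇒(c′)

Let $\lambda\ge1$, $g\in C(\mathbb T)$ and $f=U_\lambda g$. Suppose that $f$ is nonzero at $x_1,\dots,x_r$ and takes both signs there. We verify the non-crossing property by reducing to a finite chain whose states are nodal intervals of $f$.

Choose $0<\varepsilon<\min_a|f(x_a)|$ with $\mathcal J(\{|f|=\varepsilon\}\times\mathbb T)=0$. This is possible because $\mathcal J$ is $\sigma$-finite. Only finitely many components of $\{f\neq0\}$ meet $\{|f|>\varepsilon\}$. List them cyclically as $O_1,\dots,O_n$, and let $\sigma_i$ be the sign of $f$ on $O_i$. Put
$$K_i=O_i\cap\{|f|>\varepsilon\},\qquad f_i=(|f|-\varepsilon)\mathbf 1_{K_i},\qquad B_{ij}=\mathcal J(\mathbf 1_{K_i}\otimes f_j)\quad(i\ne j).$$
The $f_i$ are continuous, and the $K_i$ lie in disjoint closed arcs. So the $B_{ij}$ are finite, and by (b) the circular minors of $B$ are nonnegative.

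For all $x,y\in\mathbb T$,
$$f_i(y)-f_i(x)\ge\mathbf 1_{K_i}(x)\,\sigma_i\Big(f(y)-f(x)-\sum_{j\ne i}\sigma_jf_j(y)\Big)+\sum_{j\ne i}\mathbf 1_{K_j}(x)f_i(y). \tag{4.1}$$
For $x\notin K_i$ this is clear. For $x\in K_i$ it follows from $|f-\sum_j\sigma_jf_j|\le\varepsilon$.

Integrate (4.1) against $\kappa(dx)\,\beta^2U_\beta(x,dy)$ and let $\beta\to\infty$. The left side is $\mu(A_\beta U_1f_i)$, which tends to $\kappa(f_i)-\mu(f_i)$. On the right, $A_\beta f\to\lambda f-g$ uniformly. Lemma 2.1 gives the limits of the remaining terms, since $\mathcal J(\partial K_i\times\mathbb T)=0$. Hence
$$\kappa(f_i)-\mu(f_i)\ge\sigma_i\int_{K_i}(\lambda f-g)\,d\kappa-\sum_{j\ne i}\sigma_i\sigma_jB_{ij}+\sum_{j\ne i}B_{ji}.$$
Put $w_i=\big(\sigma_i\int_{K_i}g\,d\kappa\big)^+$. Since $\lambda\sigma_if\ge f_i$ on $K_i$ and $\mu(f_i)>0$, we obtain
$$\Lambda_{ii}:=w_i+\sum_{j\ne i}\sigma_i\sigma_jB_{ij}>\sum_{j\ne i}B_{ji}.$$

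Set $\Lambda_{ij}=-B_{ij}$ for $i\ne j$. Then $\Lambda\sigma=\tilde g$, where $\tilde g_i=\sigma_iw_i$. The matrix $\Lambda$ is strictly diagonally dominant by columns and has nonpositive off-diagonal entries. So its inverse is nonnegative, and $h=\Lambda^{-1}\mathbf 1$ has positive entries.

The matrix $Q=\mathrm{Id}-\Lambda\operatorname{diag}(h)$ has zero row sums and off-diagonal entries $B_{ij}h_j$. It is therefore a CTP generator, and
$$\big((\mathrm{Id}-Q)^{-1}\tilde g\big)_i=\sigma_i/h_i .$$

Apply Proposition 3.3 with $\eta$ so small that $\sigma_iF(p_i')\cdot\tilde g>0$ for all $i$. Then a curve in $\{\sigma_iF\cdot\tilde g>0\}$ joins $p_i'$ to some $p_{j(i)}$. In particular $\sigma_i\tilde g_{j(i)}>0$. Thus $\sigma_{j(i)}=\sigma_i$ and $w_{j(i)}>0$, so $K_{j(i)}$ contains a point at which $\sigma_ig>0$. If $x_a\in K_i$, let $y_a$ be such a point.

If $\sigma_i\neq\sigma_{i'}$, the pairs $\{i,j(i)\}$ and $\{i',j(i')\}$ are disjoint. They do not interlace, because the two curves are disjoint. So the corresponding chords $[x_a,y_a]$ are disjoint. Hence $U_\lambda$ is non-crossing, and Lemma 2.2 gives (c′). $\square$

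## 5. A saddle extension operator

A *saddle extension* is a linear map $S:C(\mathbb T)\to C(\overline D)$ such that $S1=1$, $Sg=g$ on $\mathbb T$, and every component of $\{Sg>0\}$ meets $\mathbb T$, for all $g$. Such a map satisfies $\min g\le Sg\le\max g$.

We apply operators to $\mathbb R^2$-valued functions coordinatewise, and write $\iota(x)=x$. The next estimate is a parametric form of Radó's gradient bound for saddle graphs; compare the saddle graph theorem of Petrunin and Stadler [17].

**Lemma 5.1.** *For each $g\in C^2(\mathbb T)$ there is a constant $C_g$ such that every saddle extension $S$ satisfies*
$$|Sg(p)-Sg(q)|\le C_g\,|S\iota(p)-S\iota(q)|\qquad(p,q\in\overline D).$$

*Proof.* Choose $C_g>2\|g\|$ so large that, whenever $|\xi|=C_g$, the function $g(x)+\xi\cdot x$ has exactly two critical points on $\mathbb T$. Its maximum point $x(\xi)$ is continuous in $\xi$ and satisfies $\xi\cdot x(\xi)>0$. So $\xi\mapsto x(\xi)$ has degree one.

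Suppose that $Sg(p)-Sg(q)>C_g|S\iota(p)-S\iota(q)|$. By continuity we may assume $p,q\in D$. Let $u_\xi=Sg+\xi\cdot S\iota-c_\xi$, with the constant $c_\xi$ chosen so that $u_\xi(p)=-u_\xi(q)$. Then $u_\xi(p)>0>u_\xi(q)$.

The set $O_\xi=\{u_\xi>0\}$ meets $\mathbb T$ in an arc containing $x(\xi)$. Each of its components meets this arc, so $O_\xi$ is connected. A curve in $\{u_\xi<0\}$ joins $q$ to $\mathbb T$, so no loop in $O_\xi$ winds around $q$. Therefore $\arg(\,\cdot-q)$ has a unique continuous branch $\theta_\xi$ on $O_\xi$ with a fixed value at $p$.

A curve from $p$ to $x(\xi)$ in $O_\xi$, together with a small neighbourhood of $x(\xi)$, remains in $O_{\xi'}$ for $\xi'$ near $\xi$. Hence $\theta_\xi(x(\xi))$ is a continuous argument of the loop $x(\xi)-q$. This is impossible, since that loop has winding number one. $\square$

From now on assume (c′), and put
$$\gamma=U_1\iota:\mathbb T\to\overline D,\qquad\Gamma(x,s)=(1-s)\gamma(x)+sx\quad(0\le s\le1).$$

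**Proposition 5.2.** *There is a saddle extension $H$ such that $H\iota(z)=z$ on $\overline D$ and*
$$Hg(\Gamma(x,s))=(1-s)U_1g(x)+sg(x)\qquad(g\in C(\mathbb T)). \tag{5.1}$$

*Proof.* Let $\zeta_1,\dots,\zeta_n$ be the $n$th roots of unity in cyclic order, $n\ge3$. For $\beta\ge1$,
$$Q_{ij}=\beta^2U_\beta\big(\zeta_i,[\zeta_j,\zeta_{j+1})\big)-\beta\mathbf 1_{\{i=j\}}$$
is a CTP generator. We regard functions on $\mathbb T$ as vectors by sampling them at the $\zeta_i$. The matrix $G=(\mathrm{Id}-Q)^{-1}$ is stochastic. So for $f=U_1g$, with modulus of continuity $\omega_f$,
$$\max_i|(Gg)_i-f(\zeta_i)|\le\max_i|(Qf)_i-Af(\zeta_i)|\le\beta\,\omega_f(2\pi/n)+\|A_\beta f-Af\| .$$
Choose $\beta_l,n_l\to\infty$ so that the left side tends to zero for a countable dense set of $g$, and hence for all $g$.

Let $F_l$ be given by Proposition 3.3 with $\eta=1/l$. Identify $\Delta$ with the inscribed regular $n_l$-gon in such a way that $p_i=\zeta_i$. Define $S_lg=F_l\cdot g$ on this polygon and $S_lg=g$ on $\mathbb T$, and extend harmonically to the remaining circular segments. By Proposition 3.3 and the maximum principle, $S_l$ is a saddle extension.

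The map $\Phi_l=S_l\iota$ takes values in $\overline D$ and is the identity on $\mathbb T$, so it is onto $\overline D$. By Lemma 5.1 and the density of $C^2(\mathbb T)$, the formula $(H_lg)\circ\Phi_l=S_lg$ defines a contraction $H_l:C(\mathbb T)\to C(\overline D)$. It is a saddle extension, because $\Phi_l$ maps connected sets to connected sets. Moreover $H_l\iota(z)=z$, and $H_lg$ is $C_g$-Lipschitz for $g\in C^2(\mathbb T)$.

By the Arzelà–Ascoli theorem, along a subsequence $H_lg\to Hg$ uniformly for every $g$. Suppose that a component $O$ of $\{Hg>0\}$ misses $\mathbb T$, and let $M=\max_OHg$. Then $Hg=0$ on $\partial O$. So for large $l$ the set $\{H_lg>M/2\}$ has a component inside $O$, which is impossible. Hence $H$ is a saddle extension.

Finally, fix $x$ and $s$. Choose $i=i(l)$ with $\zeta_i\to x$, and points $q_l$ with $F_l(q_l)=(1-s)F_l(p_i')+s\delta_i$. Then $S_lg(q_l)$ tends to the right side of (5.1) for every $g$. In particular $\Phi_l(q_l)\to\Gamma(x,s)$, and (5.1) follows. $\square$

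## 6. Construction of the diffusion: (c′)⇒(a)

### 6.1 The domain

For $f\in\mathcal D$ put $\hat f=H(f-Af)$. Then $\hat\gamma(z)=z$, and (5.1) becomes
$$\hat f(\Gamma(x,s))=f(x)-sAf(x). \tag{6.1}$$

We claim that
$$\Gamma(x,s)=\gamma(y)\quad\Longrightarrow\quad x=y. \tag{6.2}$$
Indeed, the hypothesis gives $f(x)-sAf(x)=f(y)$ for all $f\in\mathcal D$. If $x\ne y$, take $g$ with a strict global maximum at $x$, and $f=\beta U_\beta g$ with $\beta$ large. Then $f(x)>f(y)$ and $Af(x)=\beta(f(x)-g(x))\le0$, a contradiction.

In particular $\gamma$ is a Jordan curve. Let $\Omega\subset\overline D$ be the closed region that it bounds. We need three facts.

* (G1) If $\Gamma(x,s)\in\Omega$, then $\Gamma(x,s)=\gamma(x)$. For if $\gamma(x)\ne x$, the segment $(\gamma(x),x]$ misses $\partial\Omega$ by (6.2), and its endpoint $x$ is not interior to $\Omega$.
* (G2) Every $z\in D\setminus\Omega$ has the form $\Gamma(x,s)$. This is because $\Gamma$ is a homotopy between loops with winding numbers $0$ and $1$ about $z$.
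* (G3) If $x\in\Omega\cap\mathbb T$, then $x=\gamma(x)$ by (G1). Hence $Af(x)=0$ for all $f\in\mathcal D$, by (6.1).

For $f\in\mathcal D$ let $f^*$ be a continuous function on $\Omega$ with $f^*\circ\gamma=Af$. Only its values on $\partial\Omega$ will matter in the end.

**Lemma 6.1.** *Let $z\in\Omega$, and let $B$ be the open disc with centre $z$ and radius $\delta$. There are nonnegative measures $\pi$ on $\Omega\cap\partial B$ and $\rho$ on $\partial\Omega\cap\overline B$, whose total masses satisfy $\delta^2|\pi|+|\rho|=1$, such that*
$$\int(\hat f-\hat f(z))\,d\pi=\int f^*\,d\rho\qquad(f\in\mathcal D). \tag{6.3}$$

*Proof.* We first show that no $f\in\mathcal D$ satisfies both $\hat f<\hat f(z)$ on $\Omega\cap\partial B$ and $f^*>0$ on $\partial\Omega\cap\overline B$. Suppose one does. Let $M$ be the maximum of $\hat f$ on $\Omega\cap\overline B$, and $K$ the set where it is attained. Then $K\subset B$, and $K\subset D$ by (G3).

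We claim that $\hat f<M$ at all points outside $K$ that are close enough to $K$. This is clear for points of $\Omega$. If the claim fails, (G2) gives points $z_j=\Gamma(x_j,s_j)\notin\Omega$ with $\hat f(z_j)\ge M$ that converge to a point of $K$. We may assume that $(x_j,s_j)\to(x,s)$. By (G1) the limit point is $\gamma(x)$, so $\gamma(x_j)\in B$ for large $j$. Since $s_j>0$, (6.1) gives
$$\hat f(z_j)=f(x_j)-s_jAf(x_j)<\hat f(\gamma(x_j))\le M .$$
This contradiction proves the claim. Consequently, for $c$ slightly below $M$, the set $\{\hat f>c\}$ has a component missing $\mathbb T$. This is impossible, as $H$ is a saddle extension.

On the disjoint union of $\Omega\cap\partial B$ and $\partial\Omega\cap\overline B$, which is compact and nonempty, consider the functions equal to $\hat f-\hat f(z)$ on the first part and to $-f^*$ on the second. They form a linear space that contains no strictly negative function. By the Hahn–Banach and Riesz theorems, a nonzero nonnegative measure annihilates this space. Normalising it gives $(\pi,\rho)$. $\square$

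### 6.2 A martingale problem

Consider continuous paths $(X,L)$, where $X$ takes values in $\Omega$, and $L$ is nondecreasing and $1$-Lipschitz with $L_0=0$. Let $\mathcal C_z$ be the set of laws on such paths with $X_0=z$ and the following properties.

* (M1) $\int_0^\infty\operatorname{dist}(X_t,\partial\Omega)\,dL_t=0$.
* (M2) For every $f\in\mathcal D$, the process $\hat f(X_t)-\int_0^tf^*(X_s)\,dL_s$ is a martingale.
* (M3) The planar martingale $M_t=X_t-\int_0^t\gamma^*(X_s)\,dL_s$ has total quadratic variation $t-L_t$. Equivalently, $|M_t|^2-t+L_t$ is a martingale.

**Lemma 6.2.** *Each $\mathcal C_z$ is nonempty, and $\{(z,P):P\in\mathcal C_z\}$ is compact.*

*Proof.* The drift and the quadratic variation are uniformly Lipschitz in time, which gives tightness. On bounded time intervals, the processes in (M1)–(M3) are bounded continuous functionals of the path, which gives closedness.

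For existence, fix $\delta$. The triples $(z,\pi,\rho)$ satisfying the conclusion of Lemma 6.1 form a compact set, so there is a Borel selection $z\mapsto(\pi_z,\rho_z)$. Let $X^\delta$ be the jump process with the bounded rate kernel $\pi_z$, and put $L^\delta_t=\int_0^t|\rho_{X^\delta_s}|\,ds$. By (6.3),
$$\hat f(X^\delta_t)-\int_0^t\rho_{X^\delta_s}(f^*)\,ds$$
is a martingale. The integral differs from $\int_0^tf^*(X^\delta_s)\,dL^\delta_s$ by at most $t\,\omega_{f^*}(\delta)$. For $f=\gamma$, the total predictable quadratic variation of this martingale is
$$\int_0^t\delta^2|\pi_{X_s^\delta}|\,ds=t-L^\delta_t .$$
Also, $L^\delta$ increases only when $X^\delta$ is within distance $\delta$ of $\partial\Omega$.

By Aldous's criterion the laws of $(X^\delta,L^\delta)$ are tight. The jumps have size $\delta$, so every limit as $\delta\to0$ has continuous paths. All the processes above are uniformly bounded on bounded time intervals, so the limit satisfies (M1)–(M3). $\square$

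### 6.3 A strong Markov solution

We use Krylov's selection argument [9], in the form given in [19, Chapter 12]. For every bounded stopping time $T$ of the right-continuous canonical filtration, the family $(\mathcal C_z)$ has the following properties.

* (S1) The sets are nonempty and compact, and depend on $z$ in a Borel way.
* (S2) If $P\in\mathcal C_z$, the conditional law of $(X_{T+\cdot},L_{T+\cdot}-L_T)$ given $\mathcal F_{T+}$ belongs almost surely to $\mathcal C_{X_T}$.
* (S3) If $P\in\mathcal C_z$ and $y\mapsto P'_y\in\mathcal C_y$ is Borel, then following $P$ up to $T$ and $P'_{X_T}$ afterwards gives a law in $\mathcal C_z$.

Property (S1) follows from Lemma 6.2. The other two follow from optional stopping, since the martingales are continuous and their increments and quadratic variations are additive under shifts. Countably many $f$ suffice in (M2), because $\|\hat f\|\le\|f-Af\|$ and the graph of $A$ is separable.

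For $\lambda>0$ and $\phi\in C(\Omega)$, let $W(P)=\mathbb E_P\int_0^\infty e^{-\lambda t}\phi(X_t)\,dt$. Let $v(z)$ be its maximum on $\mathcal C_z$, and $\mathcal C'_z$ the set of maximisers. The family $(\mathcal C_z')$ satisfies (S1) and has Borel selections [19, Section 12.1]. For $P\in\mathcal C'_z$,
$$v(z)=W(P)\le\mathbb E_P\Big[\int_0^Te^{-\lambda t}\phi(X_t)\,dt+e^{-\lambda T}v(X_T)\Big]\le v(z).$$
The first inequality follows from (S2), and the second from (S3) applied to any Borel selection of maximisers. So both are equalities, which means that $(\mathcal C'_z)$ also satisfies (S2) and (S3).

Repeat this step along an enumeration of the pairs $(\lambda,\phi)$ with $\lambda$ rational and $\phi$ in a countable dense set, and intersect the resulting decreasing families. The intersection satisfies (S1) and (S2). By uniqueness of Laplace transforms, all its members starting at $z$ give $X_t$ the same law $p_t(z,\cdot)$, which is Borel in $z$. By (S2), the conditional law of $X_{T+t}$ given $\mathcal F_{T+}$ is $p_t(X_T,\cdot)$.

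We thus obtain laws $\mathbb P^z\in\mathcal C_z$ under which $X$ is a continuous strong Markov process on $\Omega$.

### 6.4 Identification of the trace

By (M3), $L_t=t-\langle X\rangle_t$, so $L$ is a continuous additive functional of $X$. By (M1) it increases only on $\partial\Omega$. On the event $\{L_\infty<\infty\}$ the continuous martingale $M$ would be bounded and have infinite quadratic variation. Hence $L_\infty=\infty$ almost surely.

Put $Z'_u=\gamma^{-1}(X_{\tau_u})$. The martingale in (M2) is bounded up to time $\tau_u$. So under $\mathbb P^{\gamma(x)}$ the process
$$f(Z'_u)-\int_0^uAf(Z'_v)\,dv$$
is a martingale with mean $f(x)$, for every $f\in\mathcal D$. Taking $u=0$ gives $Z'_0=x$. The martingale problem for a Feller generator on its full domain has a unique solution [5, Theorem 4.4.1], so $Z'$ has the law of $Z$.

Under $\mathbb P^{\gamma(x)}$, the process $X_{t\wedge\tau_0}$ is a bounded martingale that starts and ends at $\gamma(x)$. It is therefore constant, and $\tau_0=\langle X\rangle_{\tau_0}=0$. So $L$ is a boundary local time.

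If $x$ is a trap of $Z$, then $\gamma(x)=x$ and $A\gamma(x)=0$. Under $\mathbb P^x$ the drift $\int_0^t\gamma^*(X_s)\,dL_s=\int_0^{L_t}A\gamma(Z'_v)\,dv$ vanishes. So $X$ is a martingale in $\overline D$ started at an extreme point, and is constant.

By the Schoenflies theorem, $\gamma$ extends to a homeomorphism $\overline D\to\Omega$. Transporting $X$ by its inverse proves (a) and the statement about traps. This completes the proof of Theorem 1.1. $\square$

## 7. Proof of Corollary 1.2

**Part 1.** Sufficiency is Kwaśnicki's theorem. For necessity, let $\nu$ be the Lévy measure and $T(t)=\nu([t,\infty))$. Given $\infty=t_0>t_1>\dots>t_r>0$, apply (d) to the points $x_a=-t_a$ and the sets $J_b=[t_b,t_{b-1})$, approximated from inside by closed intervals. Adding columns gives
$$\det\big(T(t_a+t_b)\big)_{a,b=1}^r\ge0 .$$
Thus the kernel $T(s+t)$ is positive semidefinite on $(0,\infty)$. In particular $T$ is midpoint convex, and being monotone it is continuous.

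By the Bernstein–Widder theorem [20, Chapter VI, §21], a continuous function with this positivity property has the form $T(t)=\int_{\mathbb R}e^{-st}\rho(ds)$ with $\rho\ge0$. Since $T(\infty)=0$, the measure $\rho$ is carried by $(0,\infty)$. So $\nu$ has the completely monotone density $-T'$ on $(0,\infty)$. The negative half-line is treated in the same way.

**Part 2.** The kernel $\nu(y-x)\,dy$ is CTP, by part 1 and Theorem 1.1. Multiplication by $p(x)q(y)$ preserves CTP, by the remark after Lemma 2.1. Now apply (d)⇒(a).

**Part 3.** Constant $\alpha$ is covered by part 2. Conversely, take $x_1<x_2<y_2<y_1$ and apply (d) to intervals shrinking to $y_1$ and $y_2$. This gives
$$\frac{(y_1-x_2)^{1+\alpha(x_2)}}{(y_1-x_1)^{1+\alpha(x_1)}}\ge\frac{(y_2-x_2)^{1+\alpha(x_2)}}{(y_2-x_1)^{1+\alpha(x_1)}}>0 .$$
Letting $y_1\to\infty$ shows that $\alpha(x_1)\le\alpha(x_2)$. The mirror-image argument gives the reverse inequality. $\square$
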